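\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\del}{\partial}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cP}{\mathcal P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\Lip}{\operatorname{Lip}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Curvature of Measures in Metric Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
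\maketitle

\begin{abstract}
We prove a traveling salesman theorem for arbitrary finite measures in arbitrary separable metric spaces. The Menger curvature of a measure, plus a maximal function term, is comparable to the least cost of a family of weighted curves that carries it. The constants are absolute, and no regularity, doubling or connectedness is assumed. As a consequence, Tolsa's theorem on the bi-Lipschitz invariance of curvature holds in every metric space, with the optimal dependence on the distortion. We also characterize regular subsets of regular curves in metric spaces by singular integrals. In the plane we obtain a formula for analytic capacity that involves only curves and coverings by discs, and the sharp bound for the distortion of analytic capacity under bi-Lipschitz maps.
\end{abstract}

\section{Introduction}

The new theorems are in subsection \ref{new}. They are preceded by the notation needed to read them and by an account of earlier work.

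\subsection{Basic definitions and notation}

\subsubsection*{Spaces, measures, constants}
Throughout, $(\M,d)$ is a separable metric space and $\mu$ is a finite Borel measure on it. Balls $B(x,r)$ are closed. We put
\[
\theta(x,r)=\frac{\mu(B(x,r))}{r},\qquad M\mu(x)=\sup_{r>0}\theta(x,r).
\]
The constants in $\lesssim$ and $\sim$ depend only on the number $A$ fixed below, except in Theorem \ref{regular}. In particular they depend on neither $\M$ nor $\mu$.

A set $K$ is \emph{1-Ahlfors-regular} if, for some $C$ and all $x\in K$, the length $\cH^1(K\cap B(x,r))$ is at most $Cr$ for all $r$ and at least $r/C$ for $r<\diam K$.

\subsubsection*{Menger curvature}
Write $\del_1(x,y,z)=d(x,y)+d(y,z)-d(x,z)$, and let $\del(x,y,z)$ be the minimum of $\del_1$ over all orderings of the three points. The Menger curvature $c(x,y,z)$ is the reciprocal of the circumradius of a planar triangle with the same side lengths. By Heron's formula,
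\begin{equation}\label{heron}
c(x,y,z)^2\sim\frac{\del(x,y,z)}{d(x,y)\,d(y,z)\,d(x,z)}.
\end{equation}
Triple integrals are over triples of distinct points. We set
\[
c^2(\mu)=\iiint c(x,y,z)^2\,d\mu^3,\qquad
\cE(\mu)=c^2(\mu)+\int (M\mu)^2\,d\mu .
\]
If $\mu(B(x,r))\le r$ for all balls, the last term is at most $\mu(\M)$.

\subsubsection*{Routes and networks}
Fix $A\ge100$. A \emph{route} consists of a length $\ell>0$, a weight $w>0$, and a set $S\subset\M$ that is a 1-Lipschitz image of a subset of $[0,\ell]$. In a normed space one may think of $S$ as a curve of length at most $\ell$. The route \emph{serves} the ball $B(x,r)$ if
\[
\ell\ge r\qquad\text{and}\qquad S\cap B(x,Ar)\ne\emptyset .
\]
A \emph{network} $\N$ is a countable family of routes $(S_i,\ell_i,w_i)$. It \emph{carries} $\mu$ if every ball $B(x,r)$ of positive measure is served by a route of weight at least $\theta(x,r)$. Define
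\[
\cost(\N)=\sum_i w_i^3\ell_i,\qquad
\cT(\mu)=\inf\{\cost(\N):\N\text{ carries }\mu\}.
\]

\subsection{The plane, regular sets, metric spaces}

Curvature of measures was introduced by Melnikov \cite{Me}. In the plane it controls the Cauchy integral \cite{MV,MMV}, and it determines the analytic capacity $\gamma$.

\begin{theorem}[\cite{Me,To03}]\label{tolsa}
For compact $E\subset\C$, the capacity $\gamma(E)$ is comparable to the supremum of $\mu(E)$ over measures on $E$ with $\mu(B(x,r))\le r$ for all discs and $c^2(\mu)\le\mu(E)$.
\end{theorem}

The geometric meaning of curvature comes from the traveling salesman theorem of Jones and Okikiolu \cite{Jo,Ok}. For regular planar sets it is described by the theory of David and Semmes \cite{DS,MMV}. For sets of finite length, David and L\'eger \cite{Le} showed that finite curvature implies rectifiability. For general planar measures there is the corona decomposition of Tolsa \cite{To05}, developed further by Azzam and Tolsa \cite{AT}. Its main consequence is the following.

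\begin{theorem}[\cite{To05}]\label{tolsa2}
Let $f:\C\to\C$ be bi-Lipschitz. There is $C_f$ such that $c^2(f_\#\mu)\le C_f(c^2(\mu)+\mu(\C))$ whenever $\mu(B(x,r))\le r$ for all discs. Moreover $C_f^{-1}\gamma(E)\le\gamma(f(E))\le C_f\gamma(E)$ for compact $E$.
\end{theorem}

Curvature makes sense in every metric space. There a two-sided description was obtained for regular sets. One direction is due to Hahlomaa and the other to Schul.

\begin{theorem}[\cite{Ha07}]\label{hah}
Let $K$ be a 1-Ahlfors-regular subset of a complete geodesic space. If $c^2(\cH^1|_{K\cap B(z,R)})\le C_0R$ for all $z\in K$ and $R>0$, then $K$ lies in a connected 1-Ahlfors-regular set.
\end{theorem}

\begin{theorem}[\cite{Sc07}]\label{schul}
If $\Gamma$ is connected and 1-Ahlfors-regular, then the integral of $\del(x,y,z)\diam\{x,y,z\}^{-3}$ over $\Gamma^3$ is at most $C\cH^1(\Gamma)$. Here $C$ depends only on the regularity constant.
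\end{theorem}

Theorem \ref{schul} bounds the curvature of triples with comparable sides, and only such triples are needed in Theorem \ref{hah}. Hahlomaa also proved metric versions of one half of Jones' theorem \cite{Ha05} and of the David--L\'eger theorem \cite{Ha08}. G.~C.~David and Schul \cite{DSc} proved a flatness estimate for doubling curves, with a necessary loss in the exponent. The later metric theories of \cite{BHS,FV} concern regular spaces. We know of no earlier two-sided description of the curvature of a general measure on a metric space.

\subsection{New results}\label{new}

The two main theorems are proved in Section \ref{main}.

\begin{theorem}\label{formula}
For every finite measure on a separable metric space,
\[
c^2(\mu)+\int(M\mu)^2\,d\mu\ \sim\ \cT(\mu).
\]
\end{theorem}

\begin{theorem}\label{lip}
For every Lipschitz map $f$ from $\M$ into any metric space,
\begin{equation}\label{lipineq}
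\iiint\frac{\del(f(x),f(y),f(z))}{d(x,y)\,d(y,z)\,d(x,z)}\,d\mu^3\lesssim\Lip(f)\,\cE(\mu).
\end{equation}
In particular, if $\alpha\, d(x,y)\le d(f(x),f(y))\le\beta\, d(x,y)$ for all $x,y$, then
\begin{equation}\label{bilip}
\cE(f_\#\mu)\lesssim\beta\alpha^{-3}\,\cE(\mu).
\end{equation}
\end{theorem}

Three applications are proved in Section \ref{apps}. For a Lipschitz function $g:\M\to\R$ put
\[
T_{g,\epsilon}\mu(x)=\int_{d(x,y)>\epsilon}\frac{g(x)-g(y)}{d(x,y)^2}\,d\mu(y).
\]
On the line this is Calder\'on's first commutator. In the plane, the two coordinate functions give the Cauchy integral.

\begin{theorem}\label{sio}
For all $\epsilon>0$ we have $\int|T_{g,\epsilon}\mu|^2\,d\mu\lesssim\Lip(g)^2\,\cE(\mu)$.
\end{theorem}

\begin{theorem}\label{regular}
Let $K$ be a 1-Ahlfors-regular subset of a complete geodesic space. The following are equivalent.
\begin{enumerate}
\item[(i)] $K$ lies in a connected 1-Ahlfors-regular set.
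\item[(ii)] There is $C$ with $c^2(\cH^1|_{K\cap B(z,R)})\le CR$ for all $z\in K$ and $R>0$.
\item[(iii)] The operators $\varphi\mapsto T_{g,\epsilon}(\varphi\,\cH^1|_K)$ are bounded on $L^2(\cH^1|_K)$, uniformly in $\epsilon>0$ and in 1-Lipschitz $g$.
\end{enumerate}
\end{theorem}

Condition (ii) involves all triples, whatever their shape. Condition (iii) is a metric counterpart of the analytic conditions of \cite{Da,DS,MMV}.

For a network $\N$ in the plane and a disc $B$, let $w(B)$ be the supremum of the weights of the routes serving $B$, with $\sup\emptyset=0$. Define the weighted content
\[
H_\N(E)=\inf\Big\{\sum_j w(B_j)\operatorname{radius}(B_j):E\subset\bigcup_jB_j\Big\}.
\]

\begin{theorem}\label{capacity}
Let $E\subset\C$ be compact.
\begin{enumerate}
\item[(a)] With the supremum over networks of finite positive cost,
\[
\gamma(E)\sim\sup_\N\frac{H_\N(E)^{3/2}}{\cost(\N)^{1/2}}.
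\]
Thus $E$ is removable for bounded analytic functions if and only if $H_\N(E)=0$ for every network of finite cost.
\item[(b)] If $f:E\to\C$ satisfies $\alpha|x-y|\le|f(x)-f(y)|\le\beta|x-y|$, then
\[
\gamma(f(E))\gtrsim\alpha^{3/2}\beta^{-1/2}\gamma(E).
\]
For all $0<\alpha\le\beta$ this is sharp up to an absolute constant.
\end{enumerate}
\end{theorem}

For a single curve, the lower bound in (a) corresponds to Verdera's quantitative form of the Denjoy conjecture \cite[Theorem 4.31]{To14}. Part (a) says that, with weights, this bound is sharp for every compact set. For Lipschitz graphs the exponent $1/2$ in (b) goes back to Murai and David; see \cite{Mu}. Since (b) is deduced from \eqref{bilip}, that inequality is sharp too.

\section{Acknowledgments}

Several ideas below are borrowed. Telescoping the triangle excess along a curve is the method of \cite{Ok,Sc07}, and it was applied to Lipschitz maps in \cite{Sc09}. The two colors in subsection \ref{prelim} are a form of the one third trick. A sum of cubed densities times lengths appears in the packing condition of Tolsa's corona decomposition \cite{To05}, which is the closest planar relative of Theorem \ref{formula}. Stopping at low density is taken from \cite{Le}. The appendix is a variant of the constructions in \cite{Jo,Ha05}. The symmetrization in Section \ref{apps} is that of \cite{Me,MV}, and Verdera \cite{Ve} applied it to the commutator. The disjoint annuli in subsection \ref{regproof} are the ``moats'' of combinatorial optimization.

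\section{Proof of Theorems \ref{formula} and \ref{lip}}\label{main}

We prove two propositions.

\begin{proposition}\label{upper}
If $\N$ carries $\mu$ and $f$ is 1-Lipschitz, then $\int(M\mu)^2d\mu$ and the left side of \eqref{lipineq} are both $\lesssim\cost(\N)$.
\end{proposition}

\begin{proposition}\label{lower}
$\displaystyle \cT(\mu)\lesssim\int(M\mu)^2d\mu+\iiint\frac{\del(x,y,z)}{\diam\{x,y,z\}^3}\,d\mu^3$.
\end{proposition}

Taking $f$ to be the identity and using \eqref{heron} gives Theorem \ref{formula}. A general $f$ then gives \eqref{lipineq}. Inequality \eqref{bilip} follows from \eqref{heron}, \eqref{lipineq} and $M(f_\#\mu)\circ f\le\alpha^{-1}M\mu$.

Subsections \ref{prelim}--\ref{sum} prove Proposition \ref{upper}. Subsection \ref{build} proves Proposition \ref{lower}.

\subsection{Preliminaries, notation and definitions}\label{prelim}

Assume $\cost(\N)<\infty$. Embed $\M$ and $f(\M)$ isometrically in $\ell_\infty$, and extend $f$ coordinatewise to a 1-Lipschitz map of $\ell_\infty$ to itself. Put $d_f(x,y)=d(f(x),f(y))$, and let $\del^f_1$ and $\del^f$ be computed with $d_f$. Set
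\[
\Lambda=100A,\qquad r_k=\Lambda^{-k},\qquad \theta_k(x)=\theta(x,r_k)\qquad(k\in\Z).
\]

Extend the parameterization of each route to a 1-Lipschitz map on $[0,\ell]$, and attach a segment of length $(\Lambda^2+1)\ell$ at each end. This gives a 1-Lipschitz curve, defined on an interval of length $\sim\ell$, whose endpoints are at distance at least $\Lambda^2\ell$ from $S$. We take the parameter intervals to be disjoint and write $\sigma$ for all of these maps.

Let $L(\lambda)=\sum_{w_i\ge\lambda}\ell_i$. The letter $\lambda$ always denotes a power of $2$, so
\begin{equation}\label{layer}
\sum_\lambda\lambda^3L(\lambda)\sim\cost(\N).
\end{equation}

\subsubsection*{Cells}
The \emph{size} of a parameter interval is the diameter of its image. For each curve we define nested partitions, indexed by $k\in\Z$. While $r_k$ exceeds the size of the curve, the partition is trivial. After that, cut each piece of generation $k-1$ into pieces of size in $[r_k,2r_k]$. To do so, cut off pieces of size $r_k$ in turn and join the remainder to the last one. Inside each old piece, color the new cut points red and blue alternately.

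Among four consecutive cut points of generation at most $k$, at most one is old. Hence both colors occur among them. The cut points of one color and of generation at most $k$ divide the curve into closed intervals, called \emph{cells} of generation $k$. Let $\cJ_k$ consist of these cells, for both colors. Then:
\begin{itemize}
\item the cells of each color are nested, and those in $\cJ_k$ have size at most $8r_k$;
\item an interval of size less than $r_k$ contains at most one cut point of generation at most $k$, so it lies in a cell of $\cJ_k$.
\end{itemize}

For $J=[u,v]$ let $\operatorname{ch}(J)=(d+d_f)(\sigma(u),\sigma(v))$. For a cell $J$, let $\Delta(J)\ge0$ be the sum of $\operatorname{ch}$ over its children, minus $\operatorname{ch}(J)$. The sum over the cells of one curve telescopes:
\begin{equation}\label{tele}
\sum_k\sum_{J\in\cJ_k}\Delta(J)\lesssim\ell .
\end{equation}

\subsubsection*{Polygons}
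Start with a cell and repeatedly \emph{split} a cell into its children. The images of the endpoints of the resulting cells, taken in order, form a polygon. We may then \emph{insert} extra points between the two vertices belonging to a cell. The \emph{excess} of a polygon is its length minus the distance between its ends. For both $d$ and $d_f$, the triangle inequality gives the following.
\begin{enumerate}
\item[(P1)] Splitting $J$ adds at most $\Delta(J)$ to the length.
\item[(P2)] Suppose points $p$ are inserted, each in a cell of generation at least $n(p)$ whose image meets $B(p,r_{n(p)})$. This adds at most $18\sum_p r_{n(p)}$ to the length.
\item[(P3)] The excess is at least $\del_1$ of any three vertices taken in order.
\end{enumerate}

\subsection{Oscillation of the density}

Let $K_1=20\Lambda^2$. Let $N_\lambda(x)$ be the supremum of the $n$ for which there are indices $a_1<b_1<\dots<a_n<b_n$ with $\theta_{a_m}(x)\le\lambda$ and $\theta_{b_m}(x)\ge K_1\lambda$.

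\begin{lemma}\label{cross}
$\int N_\lambda\,d\mu\lesssim\lambda L(\lambda)$.
\end{lemma}

\begin{proof}
Use only the curves of weight at least $\lambda$. Call $(y,k)$ an \emph{entry} if $\theta_{k-1}(y)\le\lambda<\theta_k(y)$. For an entry, let $U(y,k)$ be the set of parameters $u$ such that $d(\sigma(u),y)\le2Ar_k$ and
\begin{equation}\label{nothigh}
\mu\big(B(\sigma(u),r_{j-1})\big)<K_1\lambda r_j\qquad\text{for all }j\ge k+2 .
\end{equation}

We claim that $|U(y,k)|\ge r_k/2$. The curve serving $B(y,r_k)$ contains an arc of diameter at least $r_k$ inside $B(y,(A+1)r_k)$. Consider the balls centered on this arc that violate \eqref{nothigh}. They lie in $B(y,r_{k-1})$, which has mass at most $\lambda\Lambda r_k$. Each has mass at least $K_1\lambda/\Lambda$ times its radius. So a disjoint family of them has total radius at most $r_k/20$. By the $5r$ covering lemma, their centers are covered by sets of total diameter at most $r_k/2$. The rest of the arc has length at least $r_k/2$, which proves the claim.

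The indices of entries are bounded below, since $\mu$ is finite. Going through $k$ in increasing order, select a maximal family of entries with disjoint sets $U$. The selected entries satisfy $\sum r_k\lesssim L(\lambda)$. Every entry $(x,k')$ can be assigned to a selected entry $(y,k)$ with $k\le k'$ and $U(x,k')\cap U(y,k)\ne\emptyset$. In that case $x\in B(y,r_{k-1})$.

Now fix $x$ and indices $a_m,b_m$ as above. There are entries $(x,k_m)$ with $a_m<k_m\le b_m$. Suppose that $m<m'$, that both entries are assigned to $(y,k)$, and that $k_m\ge k+2$. Take $u\in U(x,k_{m'})\cap U(y,k)$ and $j=b_m$. Then $k+2\le j<k_{m'}$, so $B(x,r_j)\subset B(\sigma(u),r_{j-1})$. This contradicts \eqref{nothigh} for $(y,k)$.

Hence at most three of the entries $(x,k_m)$ are assigned to any one selected entry. So $N_\lambda\le3\sum\mathbf 1_{B(y,r_{k-1})}$, the sum being over selected entries. Each of these balls has mass at most $\lambda r_{k-1}$.
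\end{proof}

Since $\theta_k\to0$ as $k\to-\infty$, we have $N_\lambda(x)\ge1$ whenever $M\mu(x)>\Lambda K_1\lambda$. Lemma \ref{cross} and \eqref{layer} therefore give $\int(M\mu)^2d\mu\lesssim\cost(\N)$.

\subsection{Following an arc}

Fix a power of two $K_2$ with $\Lambda K_1\le K_2<2\Lambda K_1$. Fix $\lambda$ until the end of subsection \ref{sum}. We use only the curves of weight at least $\lambda/K_2$ and their cells, and we write $L=L(\lambda/K_2)$.

A point $p\in\M$ is \emph{steady} at $j$ if $\theta_{j-2}(p),\dots,\theta_{j+2}(p)$ all lie in $[\lambda/K_2,K_2\lambda]$. Clearly
\begin{equation}\label{steady}
\mu\{p\in W:p\text{ is steady at }j\}\lesssim\lambda r_j\qquad\text{if }\diam W\le r_{j-2}.
\end{equation}
A point $p$ is \emph{lost} at $j$ if it is steady at $j$ and there is a parameter interval $I$ with the following properties. The arc $\sigma(I)$ lies in $B(p,6r_j)$ and has both ends at distance $6r_j$ from $p$. It meets $B(p,2r_j)$ and misses $B(p,r_{j+1})$.

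\begin{lemma}\label{lost}
The points lost at $j$ lie in a Borel set $Z_j$, where $\sum_j\mu(Z_j)\lesssim\lambda L$.
\end{lemma}

\begin{proof}
First consider lost points for which $I$ has size less than $7r_j$. The two ends of the arc and a point of it in $B(p,2r_j)$ have $\del_1\ge r_j$. Take $J\in\cJ_{j-1}$ containing $I$. Split $J$ and all its children, and insert the three points. By (P1)--(P3),
\[
\Delta(J)+\sum_{J'\text{ child of }J}\Delta(J')\ge r_j-54r_{j+1}\ge r_j/2 .
\]
By \eqref{steady}, the lost points associated with $J$ lie in a set of mass $\lesssim\lambda r_j$. Summing over $J$ and $j$ and using \eqref{tele} gives $\lesssim\lambda L$.

Next consider lost points for which $I$ has size at least $7r_j$. Let $\Gamma$ be the union of the curves. Let $h_j$ be the infimum of $\sum\diam W$ over countable covers of $\Gamma$ by sets $W$ of diameter at most $r_j$. Then $h_j$ increases with $j$, and $h_j\lesssim L$.

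Take $n$ of these lost points at mutual distances greater than $20r_j$, and a cover of $\Gamma$ admissible for $h_{j+2}$. Let $p$ be one of the points. The curve serving $B(p,r_{j+2})$ contains an arc $\tau\subset B(p,r_{j+1}/2)$ of diameter at least $r_{j+1}/4$. Since $\sigma(I)$ has diameter at least $7r_j$, adding $\tau$ to it does not increase its diameter.

No covering set meets both arcs. By connectedness, the sets meeting one of them have total diameter at least $\diam\sigma(I)+r_{j+1}/4$. Their union has diameter at most $\diam\sigma(I)+2r_{j+2}\le r_{j-1}$. Replace these sets by their union, for each of the $n$ points. Different points involve different sets, so
\[
n\,r_{j+1}/5\le h_{j+2}-h_{j-1}.
\]
Taking a maximal separated family and using \eqref{steady}, we cover these lost points by a set of mass $\lesssim\lambda(h_{j+2}-h_{j-1})$. The sum over $j$ telescopes.
\end{proof}

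Fix a large integer $N$. No estimate will depend on it. An index $j\le N$ is a \emph{stop} for $p$ if $j=N$, or $p$ is not steady at $j$, or $p\in Z_j$. For $k\le N$, let $n(p,k)$ be the first stop $j\ge k$.

Suppose that $d(\sigma(u),p)\le2r_j$, that the ends of this curve lie outside $B(p,6r_j)$, and that $j$ is not a stop for $p$. Then the component of $\sigma^{-1}(B(p,6r_j))$ containing $u$ contains a parameter mapped into $B(p,r_{j+1})$. Repeating this up to $n=n(p,j)$, we reach a parameter $u_p$ with
\begin{equation}\label{follow}
d(\sigma(u_p),p)\le r_n,\qquad \sigma([u,u_p])\subset B(p,6r_j).
\end{equation}
We call this \emph{following $p$ from $u$}. Here $[u,u_p]$ denotes the interval between the two parameters, in either order.

Let $D_j(p)$ be the sum of $\Delta(J)$ over the $J\in\cJ_j$ whose image meets $B(p,r_j)$. Put
\[
e_k(p)=r_n+\sum_{k\le j<n}D_j(p),\qquad n=n(p,k).
\]
Call $k<N$ \emph{relevant} for $p$ if $\theta_k(p)\le2\lambda$ and $\theta_{k-1}(p)\ge\lambda/\Lambda$.

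\begin{lemma}\label{errors}
$\displaystyle\int\sum_{k\text{ relevant for }p}\ \frac1{r_k}\sum_{i=k}^{n(p,k)}e_i(p)\,d\mu(p)\lesssim\lambda L$.
\end{lemma}

\begin{proof}
We have $\sum_{k\le j}(j-k+1)/r_k\lesssim1/r_j$. So the integrand is
\[
\lesssim s(p)+\sum_{j:\ p\text{ steady at }j}D_j(p)/r_j,
\]
where $s(p)$ is the number of distinct values of $n(p,k)$ for relevant $k$. By \eqref{steady} and \eqref{tele}, the second term has integral $\lesssim\lambda L$.

For each value $n$ choose one relevant $k$ with $n(p,k)=n$. The intervals $[k,n]$ are disjoint. Suppose $p$ is not steady at $n$. Then on $[k-2,n+2]$ the sequence $\theta_j(p)$ passes, in one direction or the other, across $[2\lambda,K_2\lambda]$ or across $[\lambda/K_2,\lambda/\Lambda]$. If we keep every fifth interval, the enlarged intervals are disjoint. Also $N_{\lambda/K_2}(p)\ge1$ as soon as $p$ has a relevant index, which accounts for the stop $N$. Hence
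\[
s\lesssim N_{2\lambda}+N_{\lambda/K_2}+\sum_j\mathbf 1_{Z_j}.
\]
Now apply Lemmas \ref{cross} and \ref{lost}.
\end{proof}

\subsection{Summing over triples}\label{sum}

By symmetry it suffices to consider triples in the support of $\mu$ with $d(x,y)\le d(y,z)\le d(x,z)$. Define $k\le i$ by
\[
r_{k+1}<2d(x,z)\le r_k,\qquad r_{i+1}<2d(x,y)\le r_i .
\]
The integrand of \eqref{lipineq} is $\sim\del^f(x,y,z)/(r_ir_k^2)$. It is $\lesssim r_k^{-2}$, since $\del^f(x,y,z)\le d(x,y)$.

The triple has \emph{level} $\lambda$ if the largest of $\theta_k(x),\theta_k(y),\theta_k(z)$ lies in $[\lambda,2\lambda)$. In that case $k$ is relevant for all three points. We will show that the triples of level $\lambda$ with $i<N$ contribute $\lesssim\lambda^3L$. Letting $N\to\infty$ and summing with \eqref{layer} then proves Proposition \ref{upper}. Write $n(p)=n(p,k)$.

\subsubsection*{Part I: early stops}
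Suppose $n(p)\le i$ for $p=x$ or $p=y$. The other of these two points lies in $B(p,r_{n(p)})$. This ball has mass $\lesssim\lambda r_{n(p)}$, because either $n(p)=k$ or $p$ is steady at $n(p)-1$. The point $z$ lies in $B(p,r_k)$. So for fixed $p$ and $k$, these triples contribute $\lesssim\lambda^2r_{n(p)}/r_k$.

Similarly, for fixed $z$ and $k$, the triples with $n(z)\le k+1$ contribute $\lesssim\lambda^2\lesssim\lambda^2r_{n(z)}/r_k$. By Lemma \ref{errors}, the total in both cases is $\lesssim\lambda^3L$.

\subsubsection*{Part II: the remaining triples}
Fix $k\le i$ and a point $z$ with $n(z)\ge k+2$. Let $P$ be the set of pairs $(x,y)$ that complete $z$ to a triple of level $\lambda$ with these indices and with $n(x),n(y)>i$. Put
\[
G_{k,i}(z)=e_k(z)+\sum_{j=k-1}^{i-1}\ \sum_{\substack{J\in\cJ_j\\ \sigma(J)\subset B(z,9r_{k-1})}}\Delta(J).
\]
We claim that
\begin{equation}\label{claim}
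\iint_P\del^f(x,y,z)\,d\mu^2\lesssim\lambda^2r_i^2\,G_{k,i}(z)+\iint_P\big(e_i(x)+e_i(y)\big)\,d\mu^2 .
\end{equation}

Choose a curve serving $B(z,r_{k+1})$ and a parameter $u$ with $d(\sigma(u),z)\le r_k/100$. The ends of this curve lie outside $B(z,7r_k)$. The component of $\sigma^{-1}(B(z,7r_k))$ containing $u$ lies in a cell $J_0\in\cJ_{k-1}$. Follow $z$ from $u$ to get $u_z\in J_0$.

Split $J_0$ completely down to generation $i$. Continue to split a cell containing $u_z$ until its generation is at least $n(z)$, and insert $z$ there. The resulting polygon $\Pi$ does not depend on $x$ and $y$. By (P1), (P2) and \eqref{follow}, its $d_f$-excess is $\lesssim G_{k,i}(z)$.

Given $(x,y)\in P$, follow $x$ from $u$. Let $u'$ be the parameter reached at index $i$, and $u_x$ the final one. Since $d(\sigma(u'),y)\le2r_i$, we can follow $y$ from $u'$, starting at index $i$, to get $u_y$. Then $u_x,u_y\in J_0$ and $\sigma([u_x,u_y])\subset B(x,7r_i)$. Starting from generation $i$, split the cells containing $u_x$ and $u_y$ down to generations $n(x)$ and $n(y)$, and insert $x$ and $y$. This adds $\lesssim e_i(x)+e_i(y)$ to the length.

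Suppose $i\le k+1$. Perform all the splittings first and then the three insertions. By (P3),
\[
\del^f(x,y,z)\lesssim G_{k,i}(z)+e_i(x)+e_i(y).
\]
Since $P$ has mass $\lesssim\lambda^2r_k^2\sim\lambda^2r_i^2$, this gives \eqref{claim}.

Suppose $i\ge k+2$. Here we must use that the excess of $\Pi$ is shared among its edges. For an edge $pq$ of $\Pi$, with $q$ the end nearer to the vertex $z$ in the order of $\Pi$, put $\psi(pq)=\del_1^f(p,q,z)\ge0$. These numbers telescope on each side of $z$. Their sum is at most the excess of $\Pi$, so it is $\lesssim G_{k,i}(z)$.

The cells of generation $i$ under $J_0$ that meet $[u_x,u_y]$ have images in $B(x,15r_i)$. This ball does not contain $\sigma(u_z)$, because $d(x,z)>r_{k+1}/2$ and $d(\sigma(u_z),z)\le r_{k+2}$. So these cells give a block of consecutive edges of $\Pi$ on one side of $z$. Say the block runs from $p$ to $q$, towards $z$, and has $d_f$-length $l$. Then
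\[
\sum_{\rm block}\psi=l+d_f(q,z)-d_f(p,z).
\]
Split and insert $x$ and $y$ in this block. If $x$ comes first, then
\[
d_f(p,x)+d_f(x,y)+d_f(y,q)\le l+C\big(e_i(x)+e_i(y)\big).
\]
Combine this with $d_f(y,z)\le d_f(y,q)+d_f(q,z)$ and $d_f(x,z)\ge d_f(p,z)-d_f(p,x)$. We get
\[
\del^f(x,y,z)\le\sum_{\rm block}\psi+C\big(e_i(x)+e_i(y)\big).
\]
The same holds if $y$ comes first. The point $x$ is steady at $i$, and $y\in B(x,r_i)$. So by \eqref{steady}, the pairs whose block contains a given edge have mass $\lesssim\lambda^2r_i^2$. Integration gives \eqref{claim}.

It remains to divide \eqref{claim} by $r_ir_k^2$, integrate in $z$, and sum over $k\le i$. There are three terms.
\begin{itemize}
\item The term $e_k(z)$ has total coefficient $\sum_{i\ge k}\lambda^2r_i/r_k^2\lesssim\lambda^2/r_k$.
\item The term $e_i(p)$, for $p=x$ or $y$, has coefficient $\lesssim(\lambda r_i)(\lambda r_k)/(r_ir_k^2)=\lambda^2/r_k$ after we integrate out the other two points.
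\item The point $z$ is steady at $k$. So by \eqref{steady}, the term $\Delta(J)$ with $J\in\cJ_j$ has total coefficient
\[
\lesssim\sum_{k\le j+1}\ \sum_{i\ge j+1}\lambda^3r_i/r_k\lesssim\lambda^3 .
\]
\end{itemize}
Lemma \ref{errors} bounds the first two contributions by $C\lambda^3L$, and \eqref{tele} does the same for the third. This proves Proposition \ref{upper}. \qed

\subsection{Construction of a network}\label{build}

We now prove Proposition \ref{lower}, working in $\M$ itself. Assume that its right side is finite. The routes will pass through points drawn at random from $\mu$. Their lengths are controlled by the following lemma, proved in the appendix.

\begin{lemma}\label{nets}
Let $s_j=s_0(2/3)^j$, and let $V_0\subset V_1\subset\cdots$ be finite sets, with $V_0$ a single point. Suppose that the points of $V_j$ are at mutual distances at least $s_j$ and, for $j\ge1$, within $1.7s_j$ of $V_{j-1}$. Let $\Sigma$ be the sum of $\del$ over the three-point sets that, for some $j$, lie in $V_j$ and have diameter at most $48s_j$. If $\Sigma<\infty$, then $\bigcup V_j$ is a 1-Lipschitz image of a subset of $[0,C(s_0+\Sigma)]$, with $C$ absolute.
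\end{lemma}

Put $t_j=(2/3)^j$ for $j\in\Z$, and
\[
\kappa_j(x)=t_j^{-3}\iint_{B(x,2000t_j)^2}\del(x,y,z)\,d\mu(y)\,d\mu(z).
\]
Summing a geometric series gives
\begin{equation}\label{kappa}
\sum_j\int\kappa_j\,d\mu\lesssim\iiint\frac{\del(x,y,z)}{\diam\{x,y,z\}^3}\,d\mu^3 .
\end{equation}

For each $j$ there is a disjoint family $\cP_j$ of balls of radius $t_j$ with this property: every ball of radius $t_j$ and positive mass meets a member of $\cP_j$ having at least half its mass. To construct it, go through the dyadic ranges of mass in decreasing order, and each time add as many disjoint balls as possible. These families do not depend on the level $\lambda$ chosen below.

\subsubsection*{Part I: roots}
Fix $\lambda$ and put $\eta=\epsilon\lambda$. The small absolute constant $\epsilon$ is chosen later. We select certain balls, called \emph{roots}. For a root $R\in\cP_k$ define
\[
F_k^R=R,\qquad F_j^R=\{x\in F_{j-1}^R:\theta(x,t_j)\ge\eta\}\quad(j>k),\qquad F^R_\infty=\bigcap_jF_j^R .
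\]

Go through $k$ in increasing order, and for each $k$ through the finitely many $B\in\cP_k$ with $\mu(B)\ge\lambda t_k/3$. There are none when $k$ is very negative. Declare $B$ a root if $\dist(B,F_k^R)>4t_k$ for all roots $R$ chosen so far. Then for each $j$ the sets $F_j^R$ are at mutual distances greater than $4t_j$.

A root $R\in\cP_k$ \emph{uses} itself. For $j>k$ it also uses each $B\in\cP_j$ with $\mu(B)\ge\eta t_j/2$ and $\dist(B,F_j^R)\le t_j$. No ball is used by two roots.

Divide the set $F^R_{j-1}\setminus F^R_j$ into two parts. Let $X_j^R$ be the part where $\kappa_j\le\epsilon\eta^2$, and $Y_j^R$ the rest. Put
\[
m_R=\sum_j\mu(X_j^R),\qquad m_R'=\sum_j\mu(Y_j^R),\qquad
Q_R=\sum_j\sum_{\substack{B\in\cP_j\\ \text{used by }R}}\frac{t_j}{\mu(B)}\int_B\kappa_j\,d\mu .
\]
These numbers are finite.

\subsubsection*{Part II: one route for each root}

\begin{lemma}\label{root}
For each root $R\in\cP_k$ there is a route that passes within $43t_j$ of every point of $F_j^R$, for all $j\ge k$, and whose length satisfies
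\[
t_k\le\ell_R\lesssim\lambda^{-1}\big(\mu(F_\infty^R)+m_R'\big)+\lambda^{-2}Q_R .
\]
\end{lemma}

\begin{proof}
We omit the index $R$. The \emph{samples} of generation $j\ge k$ are of two kinds. For each used $B\in\cP_j$, take one point with law $\mu|_B/\mu(B)$. For $j>k$, also take the points of a Poisson process with intensity $\mu|_{X_j}/(\eta t_j)$. All choices are independent. Almost surely each generation is finite.

Let $V_k$ consist of the single sample of generation $k$. Let $V_j\supset V_{j-1}$ be a maximal set of samples of generation at most $j$ at mutual distances at least $40t_j$. Every point of $F_j$ is within $3t_j$ of a sample of generation $j$, and hence within $43t_j$ of $V_j$. A sample of generation $j$ is within $3t_j$ of $F_{j-1}$. So its distance to $V_{j-1}$ is at most $3t_j+43t_{j-1}<1.7\cdot40t_j$. Older samples are within $40t_{j-1}$ of $V_{j-1}$.

Lemma \ref{nets} therefore applies. The set $V=\bigcup V_j$ is a route of length $\ell=C(t_k+\Sigma)$, where $C\ge1$ and
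\[
\Sigma=\sum_j\ \sum_x\ \sum_{y,z}\del(x,y,z).
\]
Here $x$ runs over the samples of generation $j$, and $y,z$ over pairs of other samples of generation at most $j$ in $B(x,2000t_j)$.

The samples of generation at most $j$ have total intensity at most $9\mu/(\eta t_j)$. By independence, the expected sum over triples of distinct samples is at most the integral against the product of the intensities. Since $\kappa_j\le\epsilon\eta^2$ on $X_j$, we get
\begin{equation}\label{one}
\E\,\ell\le C\big(t_k+81\eta^{-2}Q+81\epsilon\,m/\eta\big)<\infty .
\end{equation}

We next show that
\begin{equation}\label{two}
m/\eta\le12\,\E\,\ell .
\end{equation}
Give a Poisson sample $y\in X_j$ the weight $t(y)=t_j$. The expected total weight is $m/\eta$. Call $y$ \emph{good} if the other Poisson samples in $B(y,t(y))$ have total weight at most $2t(y)$. The sets $X_j$ are disjoint, so the expected weight in this ball is at most $\mu(B(y,t(y)))/\eta<t(y)$. By the Mecke formula \cite[Theorem 4.1]{LP} and Markov's inequality, the good samples have expected total weight at least $m/(2\eta)$.

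Go through the good samples in order of decreasing weight. Keep $y$ unless it lies in $B(y',t(y'))$ for some $y'$ already kept. The total weight of the good samples is at most three times that of the kept ones. Kept samples satisfy $d(y,y')\ge(t(y)+t(y'))/2$, and they lie in the closure of $V$. Ordering finitely many of them along the route shows that their total weight is at most $\ell+t_k\le2\ell$. This proves \eqref{two}.

Finally, $\lambda t_k/3\le\mu(R)=\mu(F_\infty)+m'+m$. So
\begin{equation}\label{three}
t_k\le3\lambda^{-1}\big(\mu(F_\infty)+m'\big)+3\epsilon\,m/\eta .
\end{equation}
Substitute \eqref{three} and then \eqref{two} into \eqref{one}. If $\epsilon$ is a small enough absolute constant, the terms containing $m$ are absorbed into the left side. Now choose an outcome with $\ell\le\E\,\ell$.
\end{proof}

Give these routes the weight $2\lambda$. Let $\N$ consist of the routes of all roots, for all $\lambda$.

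We check that $\N$ carries $\mu$. Let $\lambda\le\theta(x,r)<2\lambda$ and $t_{k+1}<r\le t_k$. Then $B(x,t_k)$ meets some $B\in\cP_k$ with $\mu(B)\ge\lambda t_k/3$. By the choice of roots, $\dist(B,F_k^R)\le4t_k$ for some root $R$ of generation at most $k$. Its route has length at least $t_k\ge r$ and is at distance at most $50t_k<75r$ from $x$. So it serves $B(x,r)$.

It remains to bound the cost. For fixed $\lambda$, the sets $F^R_\infty$ are disjoint and lie in $\{M\mu\ge\lambda/6\}$. For fixed $\lambda$ and $j$, the sets $Y_j^R$ are disjoint. Lemma \ref{root} thus gives
\begin{align*}
\cost(\N)\lesssim{}&\sum_\lambda\lambda^2\mu\{M\mu\ge\lambda/6\}
+\sum_j\sum_\lambda\lambda^2\mu\{\kappa_j>\epsilon^3\lambda^2\}\\
&+\sum_j\sum_{B\in\cP_j}\Big(\sum_{\lambda\le2\mu(B)/(\epsilon t_j)}\frac{\lambda t_j}{\mu(B)}\Big)\int_B\kappa_j\,d\mu .
\end{align*}
Summing the geometric series in $\lambda$, we get $\cost(\N)\lesssim\int(M\mu)^2d\mu+\sum_j\int\kappa_j\,d\mu$. With \eqref{kappa}, this proves Proposition \ref{lower}. \qed

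\section{Proofs of Theorems \ref{sio}, \ref{regular} and \ref{capacity}}\label{apps}

\subsection{Singular integrals}

Let $\Lip(g)\le1$ and $k(x,y)=(g(x)-g(y))/d(x,y)^2$. Put
\[
p_g(x,y,z)=k(x,y)k(x,z)+k(y,x)k(y,z)+k(z,x)k(z,y).
\]
Expanding the square and symmetrizing gives
\begin{equation}\label{sym}
\int|T_{g,\epsilon}\mu|^2d\mu=\frac13\iiint_{\text{all sides}>\epsilon}p_g\,d\mu^3+O\Big(\int(M\mu)^2d\mu\Big).
\end{equation}
Indeed, the omitted triples have $d(y,z)\le\epsilon$, while $d(x,y)$ and $d(x,z)$ exceed $\epsilon$. For them $|k(x,y)k(x,z)|\le2d(x,y)^{-2}$. For fixed $y$, this integrates to $\lesssim M\mu(y)^2$.

Let $a=d(x,y)$, $b=d(y,z)$ and $D=d(x,z)$, with $D$ the longest side. Let $s=(g(x)-g(y))/a$ and $t=(g(y)-g(z))/b$. A direct computation gives
\begin{equation}\label{pg}
p_g=\frac1{D^2}\Big(s^2+t^2+\frac{a^2+b^2-D^2}{ab}\,st\Big)
=\frac{(s-t)^2}{D^2}+\frac{(a+b+D)\,\del(x,y,z)}{abD^2}\,st .
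\end{equation}
The first expression shows that $p_g\ge0$ in every metric space.

Let $f(x)=(x,g(x))\in\M\times\R$, with the $\ell_2$ product metric. Consider the plane vectors $\mathbf u=a(1,s)$ and $\mathbf v=b(1,t)$. The angle between them is at most $\pi/2$ and is comparable to $|s-t|$. So the triangle with sides $|\mathbf u|,|\mathbf v|,|\mathbf u+\mathbf v|$ has $\del\gtrsim\min(a,b)(s-t)^2$. The triple $f(x),f(y),f(z)$ has the same first two sides, and its third side differs by at most $\del(x,y,z)$. Hence, by \eqref{pg},
\[
p_g\lesssim\frac{\del(x,y,z)+\del(f(x),f(y),f(z))}{abD}.
\]
Theorem \ref{sio} now follows from \eqref{sym} and \eqref{lipineq}. \qed

\subsection{Regular sets}\label{regproof}

Here constants may depend on the regularity constants and on the constants in the hypotheses. We use a fourth condition.
\begin{enumerate}
\item[(iv)] Every finite $V\subset K\cap B(z,R)$ has a spanning tree of length $\lesssim R$.
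\end{enumerate}

Assume (iv). By the last paragraph of the appendix, a countable dense subset $S$ of $K\cap B(z,R)$ is a route of length $CR$. The routes $(S,2^nCR,2^{-n}C')$, $n\ge0$, carry $\cH^1|_{K\cap B(z,R)}$ and have cost $\lesssim R$. So Theorem \ref{formula} gives (ii).

Assume (ii). Theorem \ref{hah} gives (i). Theorem \ref{sio} gives $\int_{K\cap B}|T_{g,\epsilon}(\cH^1|_{K\cap B})|^2d\cH^1\lesssim\cH^1(K\cap B)$ for balls $B$ centered on $K$. The kernel is antisymmetric and satisfies the standard size and smoothness estimates. For such kernels, this testing condition implies uniform $L^2$ boundedness, by the $T(1)$ theorem on spaces of homogeneous type \cite{DJS,Ch}. So (iii) holds.

It remains to derive (iv) from (i), and also from (iii). For $r$ a power of $2$, join two points of $V$ when their distance is at most $r$. A \emph{cluster} is a pair $(W,r)$, where $W$ is a component of this graph lying within $2r$ of another component. There are finitely many clusters. Joining components scale by scale gives a spanning tree of length at most $2\sum r$, the sum being over clusters.

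The \emph{moat} of a cluster is $\{x:r/8<\dist(x,W)<r/4\}$. On it $\dist(x,W)=\dist(x,V)$. So the moats are disjoint, and they lie in $B(z,2R)$.

If (i) holds, the connected set has length at least $r/8$ in each moat. Hence $\sum r\lesssim R$.

Suppose (iii) holds, and let $\mu=\cH^1|_{K\cap B(z,2R)}$. For each cluster put
\[
g_{W,r}=\min\big\{r/8,\ (r/4-\dist(\cdot,W))_+\big\}.
\]
Choose $v\in W$ and $v'\in V\setminus W$ with $d(v,v')\le2r$. For $x,y\in B(v,r/8)$ and $x'\in B(v',r/8)$ we have $p_{g_{W,r}}(x,y,x')\gtrsim r^{-2}$. By regularity and the positivity of $p$, it follows that $\iiint p_{g_{W,r}}d\mu^3\gtrsim r$.

Let $g=\sum\pm g_{W,r}$, with independent random signs. The moats are disjoint and the space is geodesic, so $g$ is 1-Lipschitz. Since $p_g$ is quadratic in $g$,
\[
\sum r\lesssim\sum\iiint p_{g_{W,r}}\,d\mu^3=\E\iiint p_g\,d\mu^3\lesssim R .
\]
The last step uses (iii) and \eqref{sym}, with $\epsilon\to0$. This proves Theorem \ref{regular}. \qed

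\subsection{Analytic capacity}

We first note that every nonzero measure $\mu$ on $E$ satisfies
\begin{equation}\label{mel}
\gamma(E)\gtrsim\mu(E)^{3/2}\cE(\mu)^{-1/2}.
\end{equation}
Indeed, write $\cE(\mu)=t^2\mu(E)$. The set $F=\{M\mu\le2t\}$ has at least three quarters of the mass, and $\mu|_F/(4t)$ is admissible in Theorem \ref{tolsa}. Conversely, that theorem provides a measure $\mu_E$ on $E$ with $\cE(\mu_E)\le2\mu_E(E)$ and $\mu_E(E)\gtrsim\gamma(E)$.

\subsubsection*{Part (a)}
Suppose $\gamma(E)>0$. By Theorem \ref{formula}, $\mu_E$ is carried by a network $\N$ of cost $\lesssim\mu_E(E)$. Then $H_\N(E)\ge\mu_E(E)$, so the supremum is $\gtrsim\gamma(E)$.

Now let $\N$ be any network of finite cost. Consider the tree of closed dyadic squares $Q$ meeting $E$, starting from a side length $s_0\ge\diam E$. Let $B_Q$ be the circumscribed disc, and give $Q$ the capacity $w(B_Q)\operatorname{radius}(B_Q)$. Every cut of the tree gives a cover of $E$. By the max-flow min-cut theorem, as in Frostman's lemma, there is a flow of total mass at least $H_\N(E)$ that respects the capacities. It induces a measure $\mu$ on $E$.

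Replace each route $(S,\ell,w)$ by the routes $(S,2^n\ell,C2^{-n}w)$, $n\ge0$. This multiplies the cost by a constant. A disc of radius $r$ meets a bounded number of squares of the tree with side comparable to $\min(r,s_0)$. Its mass is at most the sum of their capacities. So for large $C$ the new network carries $\mu$, with $2A$ in place of $A$. Hence $\cE(\mu)\lesssim\cost(\N)$, and \eqref{mel} completes the proof of (a).

\subsubsection*{Part (b)}
The inequality follows by applying \eqref{bilip} and \eqref{mel} to $f_\#\mu_E$.

For sharpness we may rescale so that $\alpha=1$. If $\beta<12$, the identity is an example. Otherwise let $n=\lfloor\beta/12\rfloor$. Let $E$ be the set of $u\in[0,1]$ with $\dist(u,4^{-j}\Z)\ge4^{-j}/(4n)$ for $j=1,\dots,n$. It has length at least $1/2$, so $\gamma(E)\ge1/8$ by \cite{Po}. Write
\[
u=\sum_{j=1}^n(a_j+2b_j)4^{-j}+\rho,\qquad a_j,b_j\in\{0,1\},\quad0\le\rho<4^{-n},
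\]
and set $f(u)=3\sum_{j\le n}4^{-j}(a_j,b_j)+(\rho,\rho)$.

The functional $(x_1+2x_2)/3$ has norm less than $1$ and sends $f(u)$ to $u$. So $|f(u)-f(v)|\ge|u-v|$. If $u$ and $v$ first differ in the digit $j\le n$, then $|u-v|\ge4^{-j}/(2n)$ and $|f(u)-f(v)|\le\sqrt2\,4^{1-j}$. If their first $n$ digits agree, then $|f(u)-f(v)|=\sqrt2\,|u-v|$. So $\Lip(f)\le12n\le\beta$.

The image $f(E)$ lies in the $n$th generation of the four-corner Cantor set. That set has analytic capacity $\sim n^{-1/2}$ by \cite{MTV}. Hence $\gamma(f(E))\lesssim\beta^{-1/2}\gamma(E)$. \qed

\section{Appendix}

\subsection{Proof of Lemma \ref{nets}}

We grow a tree, adding the points of $V_j\setminus V_{j-1}$ one at a time during step $j$. Each edge is either \emph{active} or \emph{retired}. A retired edge stays in the tree and is never changed. We maintain two conditions:
\begin{itemize}
\item each vertex has at most two active edges;
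\item if $av$ and $vb$ are active, then $\del_1(a,v,b)=\del(a,v,b)$.
\end{itemize}
For points of $V_j$, the equality in the second condition holds whenever $\del_1(a,v,b)\le s_j$, because $ab$ is then the longest side.

Before each insertion in step $j$, we retire all active edges longer than $24s_j$. Then, as long as there are active edges $av,vb$ with $\del_1(a,v,b)>s_j/10$, we retire one of the two and charge the triple $\{a,v,b\}$.

To insert $x$, choose $v\in V_{j-1}$ with $d(x,v)\le1.7s_j$. Apply the first of the following cases that holds.

\emph{Case 1: some active edge $vb$ has $\del_1(v,x,b)\le s_j/10$.} Replace it by the active edges $vx$ and $xb$. The length grows by $\del(v,x,b)$. If $av$ is the other active edge at $v$, then
\[
\del_1(a,v,x)\le\del_1(a,v,b)+\del_1(v,x,b)\le s_j/5 .
\]
The same holds at $b$, so both conditions persist.

\emph{Case 2: $v$ has no active edge, or has exactly one, $vb$, and $\del_1(x,v,b)\le s_j/10$.} Add $vx$ as an active edge.

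\emph{Case 3: otherwise.} Add $vx$ as a retired edge. We charge a triple containing $x$ with $\del>s_j/10$, found as follows. For each active edge $vb$ we have $\del_1(v,x,b)>s_j/10$ and $\del_1(v,b,x)\ge0.3s_j$. So $\{v,x,b\}$ will do, unless $\del_1(x,v,b)\le s_j/10$. If this happens for all active edges at $v$, then there are two of them, $va$ and $vb$. Each distance among $x,a,b$ is then within $s_j/10$ of the length of the path through $v$. Hence $\del(x,a,b)\ge2s_j-s_j/5$.

All the triples charged or used in Case 1 are counted in $\Sigma$. A triple is charged at most once for a retirement and at most once for an insertion.

Stop after finitely many steps, and let $l$ be the length of the tree. Call a retirement or an instance of Case 3 an \emph{event}, and give it the value $s_j$ if it occurs in step $j$. The edges retired for being long contribute values totalling at most $l/24$. The other events contribute at most $20\Sigma$.

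A vertex with $q$ active edges has $2-q$ \emph{free slots}. There are two free slots at the start. Cases 1 and 2 do not change their number, and each event creates two. Case 2 moves a free slot from a point of $V_{j-1}$ to a new point, so each slot is used at most once per step. Each use adds at most $2s_j$ to the length, and $\sum_{i\ge j}s_i=3s_j$. So Case 2 contributes at most $12(s_0+l/24+20\Sigma)$ in all. Cases 1 and 3 contribute at most $\Sigma$ and $20\Sigma$. Therefore
\[
l\le12s_0+l/2+261\Sigma,
\]
and $l\le l_0:=24s_0+522\Sigma$.

Finally, suppose a countable set is an increasing union of finite sets $V_j$, each with a spanning tree of length at most $l_0$. Walking around the tree gives a map $u_j:V_j\to[0,2l_0]$ with $|u_j(x)-u_j(y)|\ge d(x,y)$. A subsequence of the $u_j$ converges at every point of $\bigcup V_j$. The inverse of the limit is the required 1-Lipschitz map. \qed

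\begin{thebibliography}{MMV96}

\bibitem[AT15]{AT} J. Azzam and X. Tolsa. Characterization of $n$-rectifiability in terms of Jones' square function: Part II. \emph{Geom. Funct. Anal.} 25 (2015).

\bibitem[BHS23]{BHS} D. Bate, M. Hyde and R. Schul. Uniformly rectifiable metric spaces: Lipschitz images, bi-lateral weak geometric lemma and corona decompositions. arXiv:2306.12933.

\bibitem[Chr90]{Ch} M. Christ. \emph{Lectures on singular integral operators}. CBMS Regional Conference Series 77, 1990.

\bibitem[Dav84]{Da} G. David. Op\'erateurs int\'egraux singuliers sur certaines courbes du plan complexe. \emph{Ann. Sci. \'Ecole Norm. Sup.} 17 (1984).

\bibitem[DJS85]{DJS} G. David, J.-L. Journ\'e and S. Semmes. Op\'erateurs de Calder\'on--Zygmund, fonctions para-accr\'etives et interpolation. \emph{Rev. Mat. Iberoamericana} 1 (1985).

\bibitem[DS91]{DS} G. David and S. Semmes. Singular integrals and rectifiable sets in $\R^n$. \emph{Ast\'erisque} 193 (1991).

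\bibitem[DS21]{DSc} G. C. David and R. Schul. A sharp necessary condition for rectifiable curves in metric spaces. \emph{Rev. Mat. Iberoam.} 37 (2021).

\bibitem[FV23]{FV} K. F\"assler and I. Y. Violo. On various Carleson-type geometric lemmas and uniform rectifiability in metric spaces: Part 1. arXiv:2310.10519.

\bibitem[Hah05]{Ha05} I. Hahlomaa. Menger curvature and Lipschitz parametrizations in metric spaces. \emph{Fund. Math.} 185 (2005).

\bibitem[Hah07]{Ha07} I. Hahlomaa. Curvature integral and Lipschitz parametrization in 1-regular metric spaces. \emph{Ann. Acad. Sci. Fenn. Math.} 32 (2007).

\bibitem[Hah08]{Ha08} I. Hahlomaa. Menger curvature and rectifiability in metric spaces. \emph{Adv. Math.} 219 (2008).

\bibitem[Jon90]{Jo} P. W. Jones. Rectifiable sets and the traveling salesman problem. \emph{Invent. Math.} 102 (1990).

\bibitem[LP18]{LP} G. Last and M. Penrose. \emph{Lectures on the Poisson process}. Cambridge University Press, 2018.

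\bibitem[L\'eg99]{Le} J.-C. L\'eger. Menger curvature and rectifiability. \emph{Ann. of Math.} 149 (1999).

\bibitem[MTV03]{MTV} J. Mateu, X. Tolsa and J. Verdera. The planar Cantor sets of zero analytic capacity and the local $T(b)$-theorem. \emph{J. Amer. Math. Soc.} 16 (2003).

\bibitem[MMV96]{MMV} P. Mattila, M. S. Melnikov and J. Verdera. The Cauchy integral, analytic capacity, and uniform rectifiability. \emph{Ann. of Math.} 144 (1996).

\bibitem[Mel95]{Me} M. S. Melnikov. Analytic capacity: discrete approach and curvature of measure. \emph{Sb. Math.} 186 (1995).

\bibitem[MV95]{MV} M. S. Melnikov and J. Verdera. A geometric proof of the $L^2$ boundedness of the Cauchy integral on Lipschitz graphs. \emph{Internat. Math. Res. Notices} (1995).

\bibitem[Mur88]{Mu} T. Murai. \emph{A real variable method for the Cauchy transform, and analytic capacity}. Lecture Notes in Math. 1307, Springer, 1988.

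\bibitem[Oki92]{Ok} K. Okikiolu. Characterization of subsets of rectifiable curves in $\R^n$. \emph{J. London Math. Soc.} 46 (1992).

\bibitem[Pom60]{Po} Ch. Pommerenke. \"Uber die analytische Kapazit\"at. \emph{Arch. Math.} 11 (1960).

\bibitem[Sch07]{Sc07} R. Schul. Ahlfors-regular curves in metric spaces. \emph{Ann. Acad. Sci. Fenn. Math.} 32 (2007), 437--460.

\bibitem[Sch09]{Sc09} R. Schul. Bi-Lipschitz decomposition of Lipschitz functions into a metric space. \emph{Rev. Mat. Iberoam.} 25 (2009).

\bibitem[Tol03]{To03} X. Tolsa. Painlev\'e's problem and the semiadditivity of analytic capacity. \emph{Acta Math.} 190 (2003).

\bibitem[Tol05]{To05} X. Tolsa. Bilipschitz maps, analytic capacity, and the Cauchy integral. \emph{Ann. of Math.} 162 (2005).

\bibitem[Tol14]{To14} X. Tolsa. \emph{Analytic capacity, the Cauchy transform, and non-homogeneous Calder\'on--Zygmund theory}. Birkh\"auser, 2014.

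\bibitem[Ver01]{Ve} J. Verdera. $L^2$ boundedness of the Cauchy integral and Menger curvature. \emph{Contemp. Math.} 277 (2001).

\end{thebibliography}
\end{document}
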